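\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title[Thin monodromy and vanishing cycles]{Thin monodromy, vanishing cycles \\ and a question of Griffiths--Schmid}
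\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Griffiths and Schmid asked in 1975 whether the monodromy group of a family of projective manifolds must be arithmetic. This fails in general, even for the family of mirror quintic threefolds. We prove that, in the presence of a Picard--Lefschetz degeneration, it fails only over curves: a Zariski dense integral symplectic local system of rank at least four, with a transvection among its local monodromies, either has arithmetic monodromy or comes from a curve. In particular, every complete family of Calabi--Yau threefolds with $h^{2,1}\geq 2$ and such a degeneration has arithmetic monodromy. We also prove arithmeticity for families of K3 surfaces with at least five moduli and a maximally unipotent degeneration.
\end{abstract}

\maketitle

\section{Introduction}

Let $\V$ be a local system of free abelian groups of finite rank on a complex quasi-projective manifold $X$, with stalk $L$. Its {\it monodromy group} is the image $\Gamma$ of $\pi_1(X)$ in $\mathrm{GL}(L)$. If $G$ denotes the Zariski closure of $\Gamma$, then $\Gamma$ is called {\it arithmetic} when it has finite index in $G(\Z)$, and {\it thin} otherwise (see \cite{Sa} for a survey). For local systems of geometric origin, Hodge theory often determines $G$, but it says little about this index. The following question was raised in \cite{GS}.

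\begin{question}{\rm (Griffiths--Schmid)}\label{qGS}
Is the monodromy group of an algebraic family of projective manifolds arithmetic?
\end{question}

The answer is yes for the universal families of hypersurfaces, by work of Beauville \cite{Be}. Counterexamples were given by Deligne--Mostow \cite{DM} and Nori \cite{No}. Later, Brav and Thomas \cite{BT} found thin monodromy groups in a very familiar place: seven of the fourteen hypergeometric families of Calabi--Yau threefolds, among them the mirror quintics, have thin monodromy in $\Sp_4(\Z)$. The other seven are arithmetic \cite{SV,Si}.

These fourteen families depend on one parameter, and each has a conifold point, around which the monodromy is a Picard--Lefschetz transformation. This paper answers Question \ref{qGS} for families which have such a degeneration and depend on more than one parameter. We use the following terminology.

\begin{defn}\label{d1}
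Assume that $\V$ carries a flat symplectic form.
\begin{enumerate}
\item A {\it degeneration} is a holomorphic map from the punctured disc to $X$ which extends across the origin as a map to one, and hence to any, projective compactification of $X$. It is a {\it Picard--Lefschetz degeneration} if its monodromy $T$ is a transvection, that is, if $T-1$ has rank one.
\item We say that $\V$ {\it comes from a curve} if, on a dense Zariski open subset of some finite \'etale cover of $X$, it is the pull-back of a local system under a morphism to a smooth curve.
\end{enumerate}
The {\it number of moduli} of a variation of Hodge structure is the generic rank of the differential of its period map.
\end{defn}

For example, suppose that a family of odd-dimensional varieties acquires ordinary double points whose vanishing cycles span a line in rational homology. Then the middle cohomology has a Picard--Lefschetz degeneration. Our main result is the following (see Theorem \ref{thA}).

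\begin{thm}\label{t1}
Let $\V$ be an integral symplectic local system of rank $2g\geq 4$ on a quasi-projective manifold. Assume that its monodromy group is Zariski dense in $\Sp_{2g}$, and that it has a Picard--Lefschetz degeneration. Then either the monodromy group is arithmetic, or $\V$ comes from a curve.
\end{thm}

For a variation of Hodge structure, Zariski density is automatic on the summand generated by the vanishing cycle. That summand therefore has arithmetic monodromy whenever it has at least two moduli (Theorem \ref{thVHS}). Here are two consequences. A family is called {\it complete} if its Kodaira--Spencer map is generically surjective.

\begin{cor}\label{cCY}
Consider a complete family of Calabi--Yau threefolds with $h^{2,1}\geq 2$ which has a Picard--Lefschetz degeneration. Then its monodromy group has finite index in the symplectic group of $H^3(\Z)/\mathrm{torsion}$.
\end{cor}

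\begin{cor}\label{cAV}
Consider a family of polarized abelian varieties with geometrically simple generic fiber and at least two moduli. If it has a semi-abelian degeneration of toric rank one, then its monodromy group has finite index in the symplectic group of $H^1(\Z)$.
\end{cor}

By \cite{BT}, the bound $h^{2,1}\geq 2$ in Corollary \ref{cCY} is optimal.

The closest earlier results are arithmeticity criteria which require knowledge of the intersection numbers of vanishing cycles. Janssen's theorem \cite{Ja}, which underlies \cite{Be}, needs two vanishing cycles with intersection number one. The criterion of Singh and Venkataramana \cite{SV}, in the form used by Bajpai, Dona and Nitsche \cite{BDN}, needs two independent vanishing cycles with intersection number zero. Theorem \ref{t1} needs only one vanishing cycle. It makes no assumption on the singularities of the discriminant or on the other local monodromies. Its form is reminiscent of the Corlette--Simpson dichotomy \cite{CS} for local systems of rank two.

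The proof has an arithmetic part and a geometric part. Section \ref{s2} recalls how unipotent elements detect arithmeticity. In Section \ref{s3} we show, by a congruence argument, that a transvection in a thin Zariski dense subgroup of $\Sp_{2g}(\Z)$ has virtually cyclic centralizer. Consequently, a thin local system has cyclic monodromy near a whole connected component of the boundary. In Section \ref{s4} we deduce that this component supports a fiber of a map to a curve. The method of that section, which combines finite covers, the Hodge index theorem and a theorem of Totaro \cite{To}, was used for rank two local systems by Loray, Pereira and Touzet \cite{LPT}. The applications to Hodge theory are in Section \ref{s5}.

Section \ref{s6} treats orthogonal groups, where we obtain the following (see Corollary \ref{cK3}).

\begin{thm}\label{t2}
A family of polarized K3 surfaces with at least five moduli and a degeneration of type III has arithmetic monodromy.
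\end{thm}

This is less complete than Theorem \ref{t1}, since the cases of two, three and four moduli are left open.

\medskip

All varieties are complex and irreducible, and all covers are connected. A Calabi--Yau threefold is a smooth projective threefold with trivial canonical bundle and $b_1=0$.


\section{Unipotent elements and arithmeticity}\label{s2}

This section collects the facts about arithmetic groups that we use. Let $V$ be a finite-dimensional $\Q$-vector space with a lattice $L$. Let $G$ be either $\Sp(V)$ with $\dim V\geq 4$, or $\SO(V)$ for a quadratic form of signature $(2,n)$ with $n\geq 3$. We write $\mathfrak g$ for the Lie algebra of $G$ over $\Q$, and $G(\Z)$ for the stabilizer of $L$.

\begin{defn}
For a subgroup $\Gamma\subset G(\Z)$, let $\fN=\fN(\Gamma)$ be the set of nilpotent elements $N\in\mathfrak g$ such that $\exp(mN)\in\Gamma$ for some integer $m>0$.
\end{defn}

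The set $\fN$ is stable under conjugation by $\Gamma$ and under multiplication by rational numbers.

\begin{lemma}\label{malcev}
Let $U\subset G$ be a unipotent subgroup defined over $\Q$, with Lie algebra $\fu$. Then $\fN\cap\fu$ is a Lie subalgebra of $\fu$. If $\fu\subset\fN$, then $\Gamma\cap U$ is a lattice in $U(\R)$.
\end{lemma}

\begin{proof}
Let $U'$ be the Zariski closure of $\Gamma\cap U$, and let $\fu'$ be its Lie algebra over $\Q$. By Malcev's theorem \cite[Theorem 2.1]{Ra}, $\Gamma\cap U$ is a cocompact lattice in $U'(\R)$. Hence it has finite index in $U'\cap G(\Z)$. For $N\in\fu'$, the element $\exp(mN)$ preserves $L$ when $m$ is sufficiently divisible. It follows that $\fN\cap\fu=\fu'$, which gives both assertions.
\end{proof}

The next theorem is due in this generality to Benoist and Miquel. It builds on work of Tits, Vaserstein, Raghunathan, Venkataramana and Oh; see in particular \cite{Oh}.

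\begin{thm}{\rm (\cite{BM})}\label{BM}
Let $H$ be an almost simple real algebraic group of real rank at least two. A discrete Zariski dense subgroup of $H$ which contains a lattice of the unipotent radical of a proper parabolic subgroup is a lattice in $H$.
\end{thm}

A lattice of $G(\R)$ contained in $G(\Z)$ has finite index in $G(\Z)$. So Lemma \ref{malcev} and Theorem \ref{BM} give the following.

\begin{cor}\label{crit}
Let $\Gamma\subset G(\Z)$ be Zariski dense in $G$. If $\fN(\Gamma)$ contains the Lie algebra of the unipotent radical of a proper parabolic subgroup defined over $\Q$, then $\Gamma$ is arithmetic.
\end{cor}


\section{Transvections in thin symplectic groups}\label{s3}

The aim of this section is to determine the stabilizer of a vanishing cycle in a thin group. Let $G=\Sp(V)$ with $\dim V\geq 4$, and scale the symplectic form so that it is integral on $L$. Throughout the section, $\Gamma\subset G(\Z)$ is Zariski dense in $G$.

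For $x,y\in V$, define $xy\in\mathfrak g$ by
\[
(xy)(z)=\tfrac12\big(\la z,x\ra y+\la z,y\ra x\big).
\]
This identifies $\mathrm{Sym}^2V$ with $\mathfrak g$ equivariantly. The transvections are the elements $1+c\,v^2=\exp(c\,v^2)$ with $c\neq 0$ and $v\neq0$. We call $\Q v$ the {\it axis} of such a transvection.

For $r\neq 0$, the unipotent radical of the stabilizer of $\Q r$ has Lie algebra $\fu_r=\{ra : a\in r^\perp\}$, with bracket
\begin{equation}\label{br1}
[ra,rb]=\tfrac12\la b,a\ra\, r^2 .
\end{equation}
Let
\[
\Delta=\{x\in V : x^2\in\fN(\Gamma)\}.
\]
This is a $\Gamma$-invariant union of lines, together with the origin. A line belongs to it exactly when it is the axis of a transvection in $\Gamma$.

\begin{lemma}\label{plane}
Let $x,y\in\Delta$ be orthogonal. Then $xy\in\fN$, and $\Q x+\Q y\subset\Delta$.
\end{lemma}

\begin{proof}
We may assume that $x$ and $y$ are linearly independent. The span $\mathfrak a$ of $x^2$, $xy$ and $y^2$ is the Lie algebra of an abelian unipotent subgroup. By Lemma \ref{malcev}, $\fN\cap\mathfrak a$ is a linear subspace, and it suffices to show that it equals $\mathfrak a$.

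The orbit $\Gamma x$ is Zariski dense in $V$, so there is $z\in\Delta$ which is orthogonal to neither $x$ nor $y$. Rescale $x$ and $y$ so that $\la x,z\ra=\la y,z\ra=1$. Then $r=x-y$ is orthogonal to $x$, $y$ and $z$, and
\[
r(x+y)=x^2-y^2\in\fN\cap\fu_r .
\]
Choose $m>0$ with $1+mz^2\in\Gamma$. This element fixes $r$ and sends $x+y$ to $x+y+2mz$. Hence $r(x+y)+2m\,rz\in\fN\cap\fu_r$. By Lemma \ref{malcev} and \eqref{br1}, the set $\fN$ contains $rz$, and also $[rz,r(x+y)]=r^2$. Since $x^2$, $y^2$ and $r^2$ span $\mathfrak a$, we are done.
\end{proof}

The following is a form of the Singh--Venkataramana criterion (see \cite{SV,BDN}). We include a short proof.

\begin{prop}\label{orth}
If $\Delta$ contains two linearly independent orthogonal vectors, then $\Gamma$ is arithmetic.
\end{prop}

\begin{proof}
Let $x,y$ be such vectors. For $\gamma\in G$, put
\[
z_\gamma=\la x,\gamma y\ra\,\gamma x-\la x,\gamma x\ra\,\gamma y\in x^\perp .
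\]
If $\gamma\in\Gamma$, then $z_\gamma\in\Delta$, by Lemma \ref{plane} applied to $\gamma x$ and $\gamma y$. Applying the same lemma to $x$ and $z_\gamma$ gives $xz_\gamma\in\fN$.

By Zariski density, the vectors $z_\gamma$ with $\gamma\in\Gamma$ have the same span as those with $\gamma\in G(\Q)$. Every $z\in x^\perp\setminus\Q x$ lies in an isotropic plane which is not contained in $x^\perp$, and $G(\Q)$ acts transitively on isotropic planes. So $z$ is a multiple of some $z_\gamma$, and the span is $x^\perp$. Lemma \ref{malcev} now gives $\fu_x\subset\fN$, and Corollary \ref{crit} applies.
\end{proof}

We say that $\Gamma$ has {\it level three} if it acts trivially on $L/3L$. In that case no element of $\Gamma$ has a root of unity other than $1$ as an eigenvalue. Indeed, a root of unity which is congruent to $1$ modulo $3$ in the ring of algebraic integers is equal to $1$.

\begin{thm}\label{cyclic}
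Assume that $\Gamma$ is thin and has level three. Let $\ell$ be the axis of a transvection in $\Gamma$. Then the stabilizer of $\ell$ in $\Gamma$ is infinite cyclic, generated by a transvection with axis $\ell$.
\end{thm}

\begin{proof}
Write $\ell=\Q v$ with $v\in L$, and choose an integer $c>0$ such that $T=1+c\,v^2\in\Gamma$. Let $\lambda\in\Gamma$ stabilize $\ell$. Then $\lambda v=\pm v$, and the level assumption forces $\lambda v=v$.

It is enough to show that $(\lambda-1)V\subset\ell$. Indeed, a symplectic transformation with this property has the form $1+a\,v^2$, and the numbers $a$ with $1+a\,v^2\in\Gamma$ form a nonzero discrete subgroup of $\Q$.

Suppose that $(\lambda-1)V\not\subset\ell$. Since $\Gamma v$ is Zariski dense in $V$, we can choose $w\in\Gamma v$ such that
\[
\la w,v\ra\neq0\qquad\text{and}\qquad \lambda w-w\notin\ell .
\]
Set $d=c\,\la w,v\ra^2$. Choose $m>0$ such that $\lambda^m$ acts trivially on $L/dL$. Then
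\[
\la\lambda^m w,w\ra=\la\lambda^mw-w,w\ra=kd
\]
for some integer $k$. Consider the vector
\[
w'=T^k\lambda^m w=\lambda^m w+kc\,\la w,v\ra\, v .
\]
Both $w$ and $w'$ lie in $\Gamma v\subset\Delta$, and
\[
\la w',w\ra=kd-kc\,\la w,v\ra^2=0 .
\]

We claim that $w$ and $w'$ are linearly independent. They have the same nonzero pairing with $v$. So if they were proportional they would be equal, and then $\lambda^mw-w\in\ell$. On the other hand,
\[
\lambda^mw-w=(1+\lambda+\cdots+\lambda^{m-1})(\lambda w-w).
\]
The operator $1+\lambda+\cdots+\lambda^{m-1}$ preserves $\ell$, and it is invertible by the level assumption. This gives $\lambda w-w\in\ell$, contrary to the choice of $w$.

Proposition \ref{orth} now shows that $\Gamma$ is arithmetic, a contradiction.
\end{proof}


\section{Boundary divisors and maps to curves}\label{s4}

We now turn Theorem \ref{cyclic} into a statement about the boundary of $X$, and prove Theorem \ref{t1}. The map to a curve will be provided by the following result.

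\begin{thm}{\rm (\cite[Theorem 2.1]{To})}\label{totaro}
Let $Y$ be a projective manifold. Let $Z_1,Z_2,Z_3$ be nonzero, connected, pairwise disjoint effective divisors on $Y$ whose classes span a line in $H^2(Y,\Q)$. Then there is a morphism with connected fibers from $Y$ onto a smooth curve, such that each $Z_i$ is a positive rational multiple of a fiber.
\end{thm}

In the next two lemmas, $\V$ is an integral symplectic local system of rank at least four on $X$. We assume that its monodromy group $\Gamma$ is Zariski dense in $\Sp(V)$, thin, and of level three. These properties are preserved by finite \'etale covers of $X$.

Choose a smooth projective compactification $\overline X$ whose boundary has simple normal crossings. Let $D$ be the union of those boundary components around which $\V$ has nontrivial monodromy. Then $\V$ extends to $U=\overline X\setminus D$, with the same monodromy group.

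For $p\in D$, let $\Gamma_p$ be the monodromy group of $\V$ on $B_p\setminus D$, where $B_p$ is a small polydisc centered at $p$. It is an abelian subgroup of $\Gamma$, well defined up to conjugacy. It is generated by the monodromies around the components of $D$ through $p$. An element which commutes with a transvection stabilizes its axis. So Theorem \ref{cyclic} implies:
\begin{equation}\label{star}
\parbox{0.82\textwidth}{\it if $\Gamma_p$ contains a transvection, then all nontrivial elements of $\Gamma_p$ are transvections with one and the same axis $\ell_p$.}
\end{equation}
We call a connected component $E$ of $D$ {\it special} if $\Gamma_p$ contains a transvection for some $p\in E$.

\begin{lemma}\label{link}
Let $E$ be a special component, with irreducible components $E_i$.
\begin{enumerate}
\item There is a connected open neighborhood $M$ of $E$, disjoint from $D\setminus E$, such that the monodromy group of $\V$ on $M\setminus E$ is generated by a transvection.
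\item There is a divisor $Z=\sum n_iE_i$, with all $n_i\neq0$, whose cohomology class restricts to zero on every $E_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{star} and the connectedness of $E$, the monodromy around every $E_i$ is a transvection. Hence $\ell_p$ is defined for all $p\in E$.

Let $\mathcal P$ be the locally constant sheaf of sets on $U$ whose stalks are the sets of lines in the stalks of $\V\otimes\Q$. Let $j:U\to\overline X$ be the inclusion. The stalk of $j_*\mathcal P$ at $p$ is the set of lines stabilized by $\Gamma_p$, so it contains $\ell_p$. If $q\in E$ is close to $p$, then $\Gamma_q$ is a nontrivial subgroup of $\Gamma_p$, and $\ell_p$ restricts to $\ell_q$. Thus the lines $\ell_p$ form a section of $j_*\mathcal P$ over the compact set $E$.

This section extends to an open neighborhood $M$ of $E$, which we take to be connected and disjoint from $D\setminus E$. The monodromy group of the connected manifold $M\setminus E$ therefore stabilizes the axis of a transvection in $\Gamma$. Assertion (1) follows from Theorem \ref{cyclic}.

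By (1), the monodromy defines a class $\phi\in H^1(M\setminus E,\Z)$, which takes a nonzero value $n_i$ on the meridian of $E_i$. Consider the exact sequence
\[
H^1(M\setminus E,\Z)\longrightarrow H^2(M,M\setminus E;\Z)=\bigoplus_i\Z[E_i]\longrightarrow H^2(M,\Z).
\]
The first map sends $\phi$ to $\pm\sum n_i[E_i]$. So the class of $Z=\sum n_iE_i$ vanishes on $M$, and (2) follows.
\end{proof}

\begin{lemma}\label{three}
Suppose that $D$ has a special component. Then, after replacing $U$ by a finite \'etale cover and $\overline X$ by a suitable compactification of it, $D$ has at least three special components.
\end{lemma}

\begin{proof}
Let $E$ and $M$ be as in Lemma \ref{link}, and let $C\subset\Gamma$ be the cyclic monodromy group of $M\setminus E$. The group $\Gamma$ is residually finite, and it is not metabelian since it is Zariski dense. Hence it has a finite quotient $Q$ which is not metabelian. The image of $C$ has index at least three in $Q$.

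Let $U'\to U$ be the Galois cover with group $Q$. Choose a smooth projective compactification $\overline X'$ of $U'$, with simple normal crossing boundary, to which the covering map extends as a morphism $\pi:\overline X'\to\overline X$. The boundary is then $\pi^{-1}(D)$.

The preimage of $M\setminus E$ has at least three connected components. It is the complement of a divisor in the manifold $\pi^{-1}(M)$, so $\pi^{-1}(M)$ also has at least three connected components. Each of them maps properly onto $M$, and so it contains a boundary component of $\overline X'$ dominating $E_1$. The monodromy around such a component is a nonzero power of a transvection. Since $\pi^{-1}(E)$ is open and closed in $\pi^{-1}(D)$, these boundary components lie in distinct special components.
\end{proof}

\begin{thm}\label{thA}
Let $\V$ be an integral symplectic local system of rank at least four on a quasi-projective manifold $X$. Assume that its monodromy group $\Gamma$ is Zariski dense in $\Sp(V)$ and thin, and that $\V$ has a Picard--Lefschetz degeneration. Then $\V$ comes from a curve.
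\end{thm}

\begin{proof}
We may assume that $n=\dim X\geq2$. A degeneration lifts to any finite \'etale cover after a base change $t\mapsto t^k$, and this replaces its monodromy by a positive power. So we may also assume that $\Gamma$ has level three.

The limit point of the given degeneration lies on a special component. By Lemma \ref{three}, we may assume that there are three special components $E^{(1)},E^{(2)},E^{(3)}$. Let $Z_k$ be the divisor with support $E^{(k)}$ given by Lemma \ref{link}. Write $Z_k=Z_k^+-Z_k^-$, where $Z_k^\pm$ are effective and have no common component. Changing the sign of $Z_k$ if necessary, we assume that $Z_k^+\neq0$.

Fix an ample class $H$, and set $(A,B)=A\cdot B\cdot H^{n-2}$. By the Hodge index theorem, this is a nondegenerate form with exactly one positive direction on the space of real divisor classes. By Lemma \ref{link}(2), $Z_k$ is orthogonal to every divisor supported on $E^{(k)}$. In particular,
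\begin{equation}\label{zplus}
(Z_k^+,Z_k^+)=(Z_k^+,Z_k^-)\geq0 .
\end{equation}

Suppose that $(Z_k^+,Z_k^+)>0$ for some $k$. Then the orthogonal complement of $Z_k^+$ is negative definite. For $l\neq k$ it contains the nonzero class of $Z_l^+$, which contradicts \eqref{zplus}. Hence $(Z_k^+,Z_k^-)=0$ for all $k$, so $Z_k^+$ and $Z_k^-$ have disjoint supports. As $E^{(k)}$ is connected, we get $Z_k^-=0$.

Thus $Z_1,Z_2,Z_3$ are connected, pairwise disjoint effective divisors. Their classes span a totally isotropic subspace, which must be a line. Theorem \ref{totaro} gives a morphism with connected fibers $f:\overline X\to B$ onto a smooth curve, such that $E^{(1)}$ is the support of a fiber.

Let $B^0\subset B$ be a dense Zariski open subset over which $U^0=U\cap f^{-1}(B^0)$ is a topological fiber bundle with connected fiber $F$. The image of $\pi_1(F)$ is normal in $\pi_1(U^0)$, and $\pi_1(U^0)$ surjects onto $\Gamma$. So the monodromy group $\Gamma_F$ of $F$ is normal in $\Gamma$.

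Let $M$ be the neighborhood of $E^{(1)}$ given by Lemma \ref{link}. Since $f$ is proper, we can choose $F$ inside $M\setminus E^{(1)}$. Hence $\Gamma_F$ is either trivial or generated by a transvection. In the second case $\Gamma$ would stabilize the axis of that transvection, contradicting Zariski density. Therefore $\Gamma_F$ is trivial, and the monodromy representation of $U^0$ factors through $\pi_1(B^0)$.
\end{proof}


\section{The Griffiths--Schmid question in odd weight}\label{s5}

In this section we apply Theorem \ref{thA} to variations of Hodge structure, for which the density assumption can be removed.

Let $\V$ be a polarized integral variation of Hodge structure of odd weight on a quasi-projective manifold $X$. Assume that it has a Picard--Lefschetz degeneration, with axis $\Q v$. After passing to a finite \'etale cover, we may assume that the Zariski closure $G$ of the monodromy group is connected. Let $W\subset V$ be the smallest $G$-invariant subspace containing $v$. We call the corresponding local subsystem $\W$ the {\it vanishing part} of $\V$.

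The next lemma is standard. It relies on the following result of Kazhdan and Margulis \cite[Lemme 5.11]{De1}: in characteristic zero, a Lie subalgebra of $\mathfrak{sp}(W)$ which acts irreducibly and is generated by elements of the form $x^2$ is equal to $\mathfrak{sp}(W)$.

\begin{lemma}\label{van}
The local system $\W$ is an orthogonal direct summand of $\V\otimes\Q$ as a variation of Hodge structure. Its monodromy group is Zariski dense in $\Sp(W)$.
\end{lemma}

\begin{proof}
By Deligne's semisimplicity theorem \cite{De2}, the group $G$ is reductive, and the isotypic components of $\V\otimes\Q$ are subvariations of Hodge structure.

The elements $(gv)^2$, for $g\in G(\C)$, span an ideal $\mathfrak l$ of the Lie algebra of $G_\C$. So $V_\C$ is a direct sum of simple $\mathfrak l$-modules. Since $v^2$ has rank one, it acts nontrivially on exactly one summand $W_1$, and $v\in W_1$. In particular, $W_1$ occurs in $V_\C$ with multiplicity one. As $G$ is connected and normalizes $\mathfrak l$, it preserves $W_1$. Hence $W_1=W_\C$, and $W$ is an isotypic component of $V$.

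Let $W'$ be its $G$-invariant complement. Each $(gv)^2$ preserves $W'_\C$ and has image in $W_\C$, so it kills $W'_\C$. This shows that $W'=W^\perp$. Finally, $\mathfrak l=\mathfrak{sp}(W_\C)$ by the Kazhdan--Margulis lemma.
\end{proof}

\begin{thm}\label{thVHS}
If the vanishing part $\W$ has at least two moduli, then its monodromy group is an arithmetic subgroup of $\Sp(W)$.
\end{thm}

\begin{proof}
A variation of rank two has at most one modulus, so $\dim W\geq4$. Suppose that the monodromy group is thin. By Lemma \ref{van} and Theorem \ref{thA}, $\W$ comes from a curve. So it has trivial monodromy on the fibers of a morphism to a curve, defined on a dense open subset of a finite cover of $X$.

By the theorem of the fixed part \cite[Theorem 7.22]{Sc}, a polarized variation with trivial monodromy on a quasi-projective manifold is constant. The period map of $\W$ is therefore locally constant on the general fibers, and has generic rank at most one. This is a contradiction.
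\end{proof}

\begin{proof}[Proof of Corollary \ref{cCY}]
Let $\V$ be the variation on $H^3$. At a general point $x\in X$, with fiber $Y$, the derivative of the line $H^{3,0}$ is the composition
\[
T_xX\longrightarrow H^1(Y,T_Y)\xrightarrow{\ \sim\ }\mathrm{Hom}\big(H^{3,0}(Y),H^{2,1}(Y)\big).
\]
It is surjective because the family is complete. In particular, $\V$ has at least $h^{2,1}\geq2$ moduli.

Since $h^{3,0}=1$, one of the two subvariations $\W$ and $\W^\perp$ contains $H^{3,0}$. By the surjectivity above, it also contains $H^{2,1}$. Being defined over $\Q$, it is all of $\V\otimes\Q$. As $\W\neq0$, we conclude that $\W=\V\otimes\Q$, and Theorem \ref{thVHS} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cAV}]
The monodromy $T$ of a semi-abelian degeneration is unipotent, and the rank of $T-1$ on $H^1$ is the toric rank. So we have a Picard--Lefschetz degeneration. A splitting of the variation on $H^1$ over a finite cover gives a splitting of the abelian scheme up to isogeny. Hence the vanishing part is the whole variation, and Theorem \ref{thVHS} applies.
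\end{proof}

\begin{remark}
Neither hypothesis of Theorem \ref{thVHS} can be dropped. The mirror quintic family has a Picard--Lefschetz degeneration and one modulus, and it is thin \cite{BT}. The families of curves attached to the non-arithmetic Deligne--Mostow lattices in $\mathrm{PU}(2,1)$ have two moduli, and they are thin as well \cite{DM}.
\end{remark}


\section{Orthogonal groups and families of K3 surfaces}\label{s6}

Orthogonal groups contain no transvections, so we use maximally unipotent degenerations instead. Let $V$ be a rational quadratic space of signature $(2,n)$ with $n\geq3$, and let $G=\SO(V)$. We identify $\Lambda^2V$ with $\mathfrak g$ by
\[
(a\wedge b)(z)=(b,z)\,a-(a,z)\,b .
\]
For an isotropic line or plane $I$, the unipotent radical of its stabilizer has Lie algebra $\fu_I=I\wedge I^\perp$. For $a,a'\in I$ and $u,u'\in I^\perp$, we have
\begin{equation}\label{br2}
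[a\wedge u,\,a'\wedge u']=(u,u')\,a'\wedge a .
\end{equation}

Let $\Gamma\subset G(\Z)$ be a subgroup and let $f\in V$ be a nonzero isotropic vector. The space $f^\perp/\Q f$ has signature $(1,n-1)$. By Lemma \ref{malcev},
\[
S_f=\{s\in f^\perp/\Q f : f\wedge s\in\fN(\Gamma)\}
\]
is a linear subspace of it. The following is the orthogonal counterpart of Proposition \ref{orth}.

\begin{prop}\label{hyp}
Assume that $\Gamma$ is Zariski dense in $G$, and that $S_f$ contains a hyperbolic plane over $\Q$. Then $\Gamma$ is arithmetic.
\end{prop}

\begin{proof}
Choose isotropic vectors $e,e'\in f^\perp$ with $(e,e')=1$ whose classes lie in $S_f$. For $\gamma\in G$, put
\[
\omega_\gamma=\gamma f\wedge\gamma e,\qquad h_\gamma=\omega_\gamma(f).
\]
The vector $h_\gamma$ is isotropic and orthogonal to $f$. When it is nonzero, it spans the intersection of $f^\perp$ with the isotropic plane $P_\gamma$ spanned by $\gamma f$ and $\gamma e$.

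Let $\gamma\in\Gamma$ be such that $h=h_\gamma$ satisfies
\begin{equation}\label{open}
(h,e)\neq0\qquad\text{and}\qquad(h,e')\neq0 .
\end{equation}
We claim that $f\wedge h\in\fN$. The vectors $f$ and $h$ span an isotropic plane $I$. The vector
\[
u=(h,e)\,e'-(h,e')\,e
\]
lies in $I^\perp$, and $(u,u)=-2(h,e)(h,e')\neq0$. Its class lies in $S_f$, so $f\wedge u\in\fN\cap\fu_I$.

Since $\omega_\gamma\in\fN$ and $\omega_\gamma^2=0$, there is $m>0$ such that $T=1+m\,\omega_\gamma\in\Gamma$. We have $Tf=f+mh$ and $Th=h$. So $T$ preserves $I$, and $Tf\wedge Tu\in\fN\cap\fu_I$. Moreover, $Tu-u$ lies in $P_\gamma\cap I^\perp=\Q h$, so $(u,Tu)=(u,u)$. By Lemma \ref{malcev} and \eqref{br2},
\[
[f\wedge u,\,Tf\wedge Tu]=m\,(u,u)\,h\wedge f\in\fN .
\]
This proves the claim.

Over $\C$, every isotropic vector in $f^\perp\setminus\C f$ lies in an isotropic plane which is not contained in $f^\perp$. Since $\dim V\geq5$, the group $G(\C)$ acts transitively on isotropic planes. So every such vector is a multiple of some $h_\gamma$. These vectors span $f^\perp$, and some of them satisfy \eqref{open} because $n\geq3$.

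Thus \eqref{open} defines a nonempty Zariski open subset of $G$. By Zariski density, the vectors $h_\gamma$ with $\gamma\in\Gamma$ satisfying \eqref{open} span $f^\perp$. The claim then gives $\fu_{\Q f}\subset\fN$, and Corollary \ref{crit} applies.
\end{proof}

Let $\Lambda\subset G(\Z)$ be a neat subgroup of finite index preserving the Hermitian symmetric domain of $G$. Let $Y$ be the quotient of that domain by $\Lambda$, and let $Y^*$ be its Baily--Borel compactification. The monodromy group of a closed subvariety $Z\subset Y$ is the image $\Gamma$ of $\pi_1(Z_{\rm reg})$ in $\Lambda$.

We fix a smooth projective toroidal compactification $\overline Y\to Y^*$, and use the following facts from \cite{AMRT}. The fiber over the zero-dimensional cusp defined by an isotropic vector $f$ is a finite union of strata, each isomorphic to an algebraic torus. Near a point of such a stratum $O$, of codimension $r$, there are local coordinates in which
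\[
\overline Y\setminus Y=\{t_1\cdots t_r=0\},\qquad O=\{t_1=\cdots=t_r=0\}.
\]
The monodromy around $\{t_i=0\}$ is $\exp(f\wedge s_i)$. The vectors $s_1,\dots,s_r\in f^\perp/\Q f$ are linearly independent, and $\sum a_is_i$ has positive square whenever all $a_i>0$.

\begin{lemma}\label{rank}
Suppose that the closure of $Z$ in $Y^*$ contains a zero-dimensional cusp. Then there is an isotropic vector $f$ such that $\dim S_f\geq\dim Z$ and $S_f$ contains a vector of positive square.
\end{lemma}

\begin{proof}
Let $\overline Z$ be the closure of $Z$ in $\overline Y$. Among the strata over the given cusp which meet $\overline Z$, choose one of minimal dimension, say $O$. Then $\overline Z\cap O=\overline Z\cap\overline O$ is both complete and affine, hence finite.

Let $p$ be a point of the normalization of $\overline Z$ lying over $\overline Z\cap O$, and let $\Omega$ be a small connected neighborhood of $p$. Let $F_1,\dots,F_k$ be the prime divisors of $\Omega$ lying over the boundary, and put
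\[
a_j=\big(\mathrm{ord}_{F_j}t_1,\dots,\mathrm{ord}_{F_j}t_r\big)\in\Z_{\geq0}^r .
\]
A small loop around a general point of $F_j$ has monodromy $\exp(f\wedge\sum_ia_{ji}s_i)$. The preimage of $Z_{\rm reg}$ in $\Omega$ is connected. So, for a suitable representative $f$ of the cusp, all the vectors $\sum_ia_{ji}s_i$ lie in $S_f$.

Each $t_i$ vanishes at $p$, hence along some $F_j$. So all entries of $\sum_ja_j$ are positive, and $S_f$ contains a vector of positive square.

It remains to show that the rank $s$ of the vectors $a_j$ is at least $\dim Z$. Consider the finitely generated monoid
\[
P=\{b\in\Z^r : b\cdot a_j\geq0\text{ for all }j\}.
\]
It splits as $P=P_0\oplus P_1$, where $P_0$ is its group of invertible elements and $P_1$ has rank $s$. Since $\Omega$ is normal, the monomial $t^b$ is holomorphic on $\Omega$ for $b\in P$, and it is a unit for $b\in P_0$. We obtain a holomorphic map
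\[
\Omega\longrightarrow\mathrm{Spec}\,\C[P_1]
\]
to a variety of dimension $s$. Each $t_i$ is a unit times the pull-back of a function on the target. So all the $t_i$ vanish on the fiber through $p$. This fiber lies over $\overline Z\cap O$, and is therefore finite. Hence $\dim Z\leq s$.
\end{proof}

\begin{thm}\label{thB}
Let $Z\subset Y$ be a closed subvariety of dimension at least five whose monodromy group is Zariski dense in $G$. If the closure of $Z$ in $Y^*$ contains a zero-dimensional cusp, then the monodromy group of $Z$ is arithmetic.
\end{thm}

\begin{proof}
Let $f$ be as in Lemma \ref{rank}. The space $S_f$ contains a vector of positive square and lies in a space of signature $(1,n-1)$. So it is nondegenerate, of signature $(1,\dim S_f-1)$. By Meyer's theorem \cite[Chapter IV]{Se}, an indefinite rational quadratic form in at least five variables is isotropic. Hence $S_f$ contains a hyperbolic plane, and Proposition \ref{hyp} applies.
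\end{proof}

A degeneration of K3 surfaces has {\it type III} if the logarithm $N$ of a unipotent power of its monodromy satisfies $N^2\neq0$. In that case $N^2$ has rank one, and the periods converge to a zero-dimensional cusp.

\begin{cor}\label{cK3}
Consider a family of polarized K3 surfaces over a quasi-projective manifold $X$, with at least five moduli and a degeneration of type III. Let $L$ be the transcendental lattice of a very general fiber. Then the monodromy group acts on $L$ through a subgroup of finite index in $\mathrm O(L)$.
\end{cor}

\begin{proof}
Let $V=L\otimes\Q$. It has signature $(2,n)$ with $n\geq5$. Let $K$ be the field of Hodge endomorphisms of $V$ at a very general point. After passing to a finite \'etale cover, we may assume that the monodromy commutes with $K$ and lies in a group $\Lambda$ as above.

The image of $N^2$ is a $K$-subspace of $V$ of dimension one over $\Q$, so $K=\Q$. By Zarhin's theorem \cite{Za}, the generic Hodge group is then $\SO(V)$. The connected algebraic monodromy group is a normal subgroup of it \cite{An}, and is nontrivial. Hence the monodromy group is Zariski dense in $\SO(V)$.

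The period map $X\to Y$ is algebraic \cite{Bo}. Let $Z$ be the closure of its image. A dominant morphism of smooth varieties has image of finite index on fundamental groups. So the monodromy group of $X$ has finite index in that of $Z$, and Theorem \ref{thB} applies.
\end{proof}

The monodromy acts on the N\'eron--Severi group of a very general fiber through a finite group. So Corollary \ref{cK3} implies Theorem \ref{t2}.

The number five enters only through Meyer's theorem. In view of Theorem \ref{thVHS}, we ask whether two moduli are enough.

\begin{question}
Does Theorem \ref{thB} hold for all subvarieties of dimension at least two?
\end{question}


\begin{thebibliography}{AMRT}

\bibitem[An]{An} Andr\'e, Y., {\it Mumford--Tate groups of mixed Hodge structures and the theorem of the fixed part}, Compositio Math. 82 (1992), 1--24.

\bibitem[AMRT]{AMRT} Ash, A., Mumford, D., Rapoport, M., Tai, Y.-S., {\it Smooth compactifications of locally symmetric varieties}, second edition, Cambridge University Press, 2010.

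\bibitem[BDN]{BDN} Bajpai, J., Dona, D., Nitsche, M., {\it Arithmetic monodromy in $\Sp(2n)$}, preprint, 2022.

\bibitem[Be]{Be} Beauville, A., {\it Le groupe de monodromie des familles universelles d'hypersurfaces et d'intersections compl\`etes}, Lecture Notes in Math. 1194, Springer, 1986, 8--18.

\bibitem[BM]{BM} Benoist, Y., Miquel, S., {\it Arithmeticity of discrete subgroups containing horospherical lattices}, Duke Math. J. 169 (2020), 1485--1539.

\bibitem[Bo]{Bo} Borel, A., {\it Some metric properties of arithmetic quotients of symmetric spaces and an extension theorem}, J. Differential Geom. 6 (1972), 543--560.

\bibitem[BT]{BT} Brav, C., Thomas, H., {\it Thin monodromy in $\Sp(4)$}, Compos. Math. 150 (2014), 333--343.

\bibitem[CS]{CS} Corlette, K., Simpson, C., {\it On the classification of rank-two representations of quasiprojective fundamental groups}, Compos. Math. 144 (2008), 1271--1331.

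\bibitem[De1]{De1} Deligne, P., {\it La conjecture de Weil. I}, Publ. Math. IH\'ES 43 (1974), 273--307.

\bibitem[De2]{De2} Deligne, P., {\it Un th\'eor\`eme de finitude pour la monodromie}, Discrete groups in geometry and analysis, Progr. Math. 67, Birkh\"auser, 1987, 1--19.

\bibitem[DM]{DM} Deligne, P., Mostow, G. D., {\it Monodromy of hypergeometric functions and non-lattice integral monodromy}, Publ. Math. IH\'ES 63 (1986), 5--89.

\bibitem[GS]{GS} Griffiths, P., Schmid, W., {\it Recent developments in Hodge theory: a discussion of techniques and results}, Discrete subgroups of Lie groups and applications to moduli (Bombay, 1973), Oxford University Press, 1975, 31--127.

\bibitem[Ja]{Ja} Janssen, W. A. M., {\it Skew-symmetric vanishing lattices and their monodromy groups}, Math. Ann. 266 (1983), 115--133.

\bibitem[LPT]{LPT} Loray, F., Pereira, J. V., Touzet, F., {\it Representations of quasi-projective groups, flat connections and transversely projective foliations}, J. \'Ec. polytech. Math. 3 (2016), 263--308.

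\bibitem[No]{No} Nori, M. V., {\it A nonarithmetic monodromy group}, C. R. Acad. Sci. Paris S\'er. I Math. 302 (1986), 71--72.

\bibitem[Oh]{Oh} Oh, H., {\it Discrete subgroups generated by lattices in opposite horospherical subgroups}, J. Algebra 203 (1998), 621--676.

\bibitem[Ra]{Ra} Raghunathan, M. S., {\it Discrete subgroups of Lie groups}, Springer, 1972.

\bibitem[Sa]{Sa} Sarnak, P., {\it Notes on thin matrix groups}, Thin groups and superstrong approximation, MSRI Publ. 61, Cambridge University Press, 2014, 343--362.

\bibitem[Sc]{Sc} Schmid, W., {\it Variation of Hodge structure: the singularities of the period mapping}, Invent. Math. 22 (1973), 211--319.

\bibitem[Se]{Se} Serre, J.-P., {\it A course in arithmetic}, Graduate Texts in Mathematics 7, Springer, 1973.

\bibitem[Si]{Si} Singh, S., {\it Arithmeticity of four hypergeometric monodromy groups associated to Calabi--Yau threefolds}, Int. Math. Res. Not. (2015), no. 18, 8874--8889.

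\bibitem[SV]{SV} Singh, S., Venkataramana, T. N., {\it Arithmeticity of certain symplectic hypergeometric groups}, Duke Math. J. 163 (2014), 591--617.

\bibitem[To]{To} Totaro, B., {\it The topology of smooth divisors and the arithmetic of abelian varieties}, Michigan Math. J. 48 (2000), 611--624.

\bibitem[Za]{Za} Zarhin, Yu. G., {\it Hodge groups of K3 surfaces}, J. Reine Angew. Math. 341 (1983), 193--220.

\end{thebibliography}
\end{document}
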